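\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=30truemm,bottom=30truemm,left=20truemm,right=20truemm]{geometry}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Mod}{Mod}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\sv}{\mathsf{s}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
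\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\jy}{\langle y\rangle}

\title[Classification of minimal mass blow-up solutions]{Classification of minimal mass blow-up solutions for nonlinear Schr\"odinger equations with an inverse potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equation
\[
iu_t+\Delta u+|u|^{\frac4N}u\pm|x|^{-2\sigma}u=0
\]
in $\R^N$, for all $N\ge1$ and $0<\sigma<\min\{N/2,1\}$. For the attractive sign, Matsui constructed a radial solution which has the mass of the ground state and blows up at the rate $|t|^{-1/(1+\sigma)}$. We find all $H^1$ solutions of this mass that blow up in finite time, with no symmetry or decay assumption. There are exactly three families. The first concentrates away from the origin at the pseudo-conformal rate. The second consists of Matsui's solutions. In the third, the bubble falls into the singularity and blows up at a new explicit rate, which may exceed the pseudo-conformal one. Each solution is determined, up to a constant phase, by finitely many explicit parameters. For the repulsive sign only the first family occurs.
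\end{abstract}

\section{Introduction}
Let $N\ge1$ and $0<\sigma<\min\{N/2,1\}$. This paper concerns the equation
\[
(\mathrm{NLS}\pm)\qquad iu_t+\Delta u+|u|^{\frac4N}u+Vu=0,\qquad V(x):=\pm|x|^{-2\sigma},
\]
in $\R^N$. Its Cauchy problem is locally well-posed in $H^1$, and the flow preserves $\Sigma^1:=\{u\in H^1\mid xu\in L^2\}$ (see \cite{C}). The $L^2$-norm and the energy
\[
E(u):=E_c(u)-\frac12\int V|u|^2,\qquad E_c(u):=\frac12\|\nabla u\|_2^2-\frac{1}{2+\frac4N}\|u\|_{2+\frac4N}^{2+\frac4N},
\]
are conserved. A solution can cease to exist at a finite time only if $\|\nabla u(t)\|_2\to\infty$.

\subsection{Critical problem}
Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=Q^{1+4/N}$, which is unique \cite{K}. By Weinstein's inequality \cite{W1}, $E_c(v)\ge\frac12\|\nabla v\|_2^2\,(1-(\|v\|_2/\|Q\|_2)^{4/N})$. Hence no solution with $\|u\|_2<\|Q\|_2$ blows up, with or without the potential. For $V=0$, the pseudo-conformal image of $e^{it}Q$ blows up at the rate $|t|^{-1}$. Merle \cite{Me2} proved that, modulo symmetries, no other $H^1$ solution of the same mass blows up in finite time. We prove the corresponding classification for (NLS$\pm$), which has no pseudo-conformal symmetry.

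\subsection{Main results}
A \emph{minimal-mass blow-up solution} is an $H^1$ solution on an interval $[t_0,0)$ with $\|u\|_2=\|Q\|_2$ and $\|\nabla u(t)\|_2\to\infty$ as $t\nearrow0$. Two such solutions are identified if they agree near $t=0$. We say that $u$ has the \emph{core} $(a(t),\la(t))$ if, for some real $\gamma(t)$,
\[
\la(t)^{\frac N2}e^{-i\gamma(t)}u(t,a(t)+\la(t)\,\cdot\,)\to Q\quad\text{in }H^1\qquad(t\nearrow0).
\]
Then $\la\|\nabla u\|_2\to\|\nabla Q\|_2$, and $u$ determines its core up to $o(\la)$. Put
\[
p:=\frac1{1+\sigma},\quad q:=\frac12+\sqrt{\frac14+\frac{\sigma(2\sigma+2-N)}{N(1+\sigma)^2}},\quad
c_{\rm II}:=\left(\frac{2\||y|^{-\sigma}Q\|_2}{p\||y|Q\|_2}\right)^{p},\quad c_{\rm III}:=\left(\frac2p\right)^p.
\]
Note that $q(q-1)+p(1-p)=2(1-p)/N$, so that $q>p>\frac12$.

\begin{theorem}[Classification for the attractive potential]\label{thm:plus}
Every minimal-mass blow-up solution of (NLS$+$) lies in $\Sigma^1$ and has a core of exactly one of the following types.
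\begin{itemize}
\item[(I)] $a(t)=x_0+|t|v$ and $\la(t)=\ell|t|$. The parameters are $x_0\in\R^N\setminus\{0\}$, $v\in\R^N$ and $\ell>0$.
\item[(II)] $a(t)=0$ and $\la(t)=c_{\rm II}|t|^p$. The parameter is the energy $E_0\in\R$.
\item[(III)] $a(t)=c_{\rm III}|t|^p(\omega+o(1))$ and $\la(t)=\ell|t|^q$. The parameters are the energy $E_0\in\R$, a unit vector $\omega\in\R^N$, and $\ell>0$.
\end{itemize}
Conversely, for each type and each value of its parameters there is such a solution, and it is unique up to a constant phase. The solutions of type (II) are radial.
\end{theorem}

\begin{theorem}[Classification for the repulsive potential]\label{thm:minus}
Every minimal-mass blow-up solution of (NLS$-$) lies in $\Sigma^1$ and is of type (I). For each $(x_0,v,\ell)$ there is exactly one, up to a constant phase.
\end{theorem}

An even solution has $a=o(\la)$, which is only possible for type (II). This gives the following consequence.

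\begin{corollary}
For each $E_0\in\R$, (NLS$+$) has, up to phase, exactly one radial minimal-mass blow-up solution of energy $E_0$. Every other minimal-mass blow-up solution of that energy blows up at a strictly faster rate. (NLS$-$) has no radial minimal-mass blow-up solution, in any dimension $N\ge1$.
\end{corollary}

\subsection{Outline of proof}
Section \ref{sec:pre} collects the tools. Two of its lemmas are proved in the appendices.

In Section \ref{sec:profile} we build a family of approximate solutions, accurate to any prescribed order. In Section \ref{sec:law} we solve the differential equation for its parameters.

In Section \ref{sec:dec} we show that an arbitrary minimal-mass blow-up solution is close to this family, in one of three regimes. For blow-up at the origin, the main tool is an analogue of Sundman's monotone function for total collisions in celestial mechanics (see \cite{SM}).

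In Section \ref{sec:energy} we prove that the remainder vanishes to high order. We combine the energy--Morawetz functional and the local virial identity, both introduced by Rapha\"el and Szeftel \cite{RS}, into one Lyapunov functional. It does not require knowing the blow-up rate in advance.

In Section \ref{sec:lin} we bound the linearised flow in $L^2$. This gives existence and uniqueness in Section \ref{sec:proof}, even when the nonlinearity is not $C^2$.

\subsection{Previous results}
The starting point of this paper is the following result.

\begin{theorem}[Matsui \cite{M1}]
For each $E_0\in\R$, (NLS$+$) has a radial minimal-mass blow-up solution in $\Sigma^1$ with energy $E_0$ and $\la(t)=(C+o(1))|t|^p$. If $N\ge2$, (NLS$-$) has no radial minimal-mass blow-up solution.
\end{theorem}

In \cite{M3} the existence part is quoted under the condition $\sigma<\min\{N/4,1\}$. Our proof does not rely on it. The closest result towards a classification is the following.

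\begin{theorem}[Matsui \cite{M3}]
If $N\ge2$, every radial minimal-mass blow-up solution of (NLS$+$) satisfies $\|\nabla u(t)\|_2\gtrsim|t|^{-p}$.
\end{theorem}

The construction in \cite{M1} adapts that of Le Coz, Martel and Rapha\"el \cite{LMR} for a double power nonlinearity. For regular potentials, solutions with the rate $|t|^{-1}$ were constructed in \cite{BCD,M2}. They are the model for type (I). Non-symmetric solutions with that rate on a star graph appear in \cite{BGG}. Rapha\"el and Szeftel \cite{RS} proved existence and uniqueness for the nonlinearity $k(x)|u|^2u$ in $\R^2$, at a nondegenerate maximum of $k$. There the rate is again $|t|^{-1}$. For $\sigma=1$ the pseudo-conformal symmetry survives, and the minimal solutions are classified in \cite{CG,MNN}.

\subsection{Comments regarding the main results}
To leading order, $(a,\la)$ obeys Newton's equation for the potential $\int V(a+\la y)Q^2dy$, which is homogeneous of degree $-2\sigma$. Types (II) and (III) are its two kinds of collision orbit. In type (III) the bubble falls freely, and the tidal force determines its width.

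We have $q>1$ exactly when $N<2+2\sigma$. In that case type (III) is faster than the pseudo-conformal rate. For example, $q=(1+2\sigma)/(1+\sigma)$ if $N=1$. For the Coulomb potential in $\R^3$, $p=2/3$ and $q=1$.

The theorems concern blow-up in finite time. Growth in infinite time is not discussed.

\subsection{Notations}
Replacing $u(t)$ by $\bar u(-t)$, \emph{we work from now on with $t\in(0,t_0]$ and $t\searrow0$}. The time $t_0$ is decreased whenever necessary. We put
\[
(u,v)_2:=\re\int u\bar v,\quad j(u):=\im\bar u\nabla u,\quad f(u):=|u|^{\frac4N}u,\quad F(u):=\frac{|u|^{2+4/N}}{2+4/N},\quad M:=\|Q\|_2^2,\quad M_2:=\||y|Q\|_2^2 .
\]
The differential of $f$ on $\mathbb C=\R^2$ is $df$. For a vector field $\bv$ let
\[
\Lambda_\bv:=\bv\cdot\nabla+\tfrac12\dv\bv,\qquad\nabla_\bv:=\nabla-\tfrac i2\bv,\qquad\nabla\bv(\xi,\xi):=\re\sum\partial_j\bv_l\,\xi_j\bar\xi_l .
\]
Let $\Lambda:=\frac N2+y\cdot\nabla$ and $\cL\eps:=-\Delta\eps+\eps-df(Q)\eps=L_+\re\eps+iL_-\im\eps$. The kernels of $L_+$ and $L_-$ are spanned by $\nabla Q$ and $Q$, respectively. Moreover
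\[
L_+\Lambda Q=-2Q,\quad L_-(yQ)=-2\nabla Q,\quad L_-(|y|^2Q)=-4\Lambda Q,\quad L_+\rho=|y|^2Q
\]
for a radial function $\rho$. The derivatives of $Q$ and $\rho$ are $O(\jy^CQ)$. For all $\eps\in H^1$,
\begin{equation}\label{coer}
(\cL\eps,\eps)_2\ge c\|\eps\|_{H^1}^2-C\big((\eps,Q)_2^2+|(\eps,yQ)_2|^2+(\eps,|y|^2Q)_2^2+(\eps,i\rho)_2^2\big).
\end{equation}
See \cite{W2,RS,M2} for these facts. We fix a smooth radial cut-off $\chi$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$.

Fix $r_0>\max\{1,N/2\}$ so close to this bound that $2\sigma r_0<N$ and $s_0:=4r_0/N$ satisfies $N(\frac12-\frac1{s_0})\le1-\sigma$. Let $(q_1,r_1)$ be the admissible pair with $r_1=2r_0/(r_0-1)$. Then $q_1>2$. Put $S(J):=L^\infty(J,L^2)\cap L^{q_1}(J,L^{r_1})$. On a short interval $J$, a potential bounded in $L^{r_0}+L^\infty$ maps $S(J)$ into the dual Strichartz space with norm $O(|J|^\delta)$, $\delta>0$. In particular, the Strichartz estimates \cite{C} hold for $e^{it(\Delta+V)}$ on bounded intervals.

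\section{Preliminaries}\label{sec:pre}
For $z=(a,\la)\in\R^N\times\R$ we use the scalar product $\langle z,z'\rangle:=Ma\cdot a'+M_2\la\la'$ and its norm $|z|$. For $\la\ge0$ and $z\ne0$ define
\[
W(z):=\int V(a+\la y)Q(y)^2dy,\qquad\Gamma^0(z):=\Big(\frac2M\nabla_aW,\frac2{M_2}\partial_\la W\Big).
\]
The function $W$ is homogeneous of degree $-2\sigma$, and $|W(z)|\approx|z|^{-2\sigma}$. Since $Q$ decays exponentially, $W$ is smooth up to $\{\la=0,\ a\ne0\}$. For $\la\ll|a|$,
\begin{equation}\label{tidal}
\Gamma^0_a=2\nabla V(a)+O(\la^2|a|^{-2\sigma-3}),\qquad\Gamma^0_\la=\tfrac2N\Delta V(a)\la+O(\la^3|a|^{-2\sigma-4}).
\end{equation}

\begin{lemma}\label{lem:var}
Let $v\in H^1$ and $\|v\|_2^2=M$.

(i) (Banica \cite{B}.) For real $\psi$ with $v\nabla\psi\in L^2$, we have $|\int\nabla\psi\cdot j(v)|\le\sqrt{2E_c(v)}\,\|v\nabla\psi\|_2$.

(ii) We can write $v=\la^{-N/2}e^{i\gamma}(Q+\eps)(\frac{x-a}\la)$ with $\la\approx\|\nabla v\|_2^{-1}$ and
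\[
\|\eps\|_{H^1}^2\lesssim\la^2E_c(v),\qquad\big|\||x|^{-\sigma}v\|_2-|W(a,\la)|^{1/2}\big|\lesssim\la^{1-\sigma}E_c(v)^{1/2}.
\]
\end{lemma}

\begin{proof}
Part (i) is the discriminant condition for
\begin{equation}\label{gauge}
0\le E_c(ve^{-is\psi})=E_c(v)-s\int\nabla\psi\cdot j(v)+\frac{s^2}2\|v\nabla\psi\|_2^2,\qquad s\in\R.
\end{equation}
The first bound in (ii) is trivial unless $E_c(v)\ll\|\nabla v\|_2^2$. In that case, the compactness of minimising sequences for $E_c$ (see \cite{W3}) and the implicit function theorem let us take $\eps$ small and orthogonal to $yQ$, $|y|^2Q$ and $i\rho$. Then $2(\eps,Q)_2=-\|\eps\|_2^2$ and $\la^2E_c(v)=\frac12(\cL\eps,\eps)_2+o(\|\eps\|_{H^1}^2)$, so \eqref{coer} applies. The second bound follows from Hardy's inequality $\||x|^{-\sigma}g\|_2\lesssim\|g\|_2^{1-\sigma}\|\nabla|g|\|_2^\sigma$.
\end{proof}

We use the standard identities $\partial_t|u|^2=-2\dv j(u)$ and
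\begin{equation}\label{virial}
\frac d{dt}\int\bv\cdot j(u)=\int\Big(\bv_t\cdot j(u)+2\nabla\bv(\nabla u,\nabla u)-\frac12\Delta\dv\bv\,|u|^2-\frac4N\dv\bv\,F(u)+\bv\cdot\nabla V|u|^2\Big).
\end{equation}
They hold for solutions in $\Sigma^1$ and smooth fields with bounded derivatives and $|\bv|\lesssim|x|$. All fields used in \eqref{virial} vanish at the origin, so $|\bv\cdot\nabla V|\lesssim|V|$.

\begin{lemma}[Central configurations]\label{lem:W}
Let $V>0$. By symmetry, $\Gamma^0(z)=-(\kappa_aa,\kappa_\la\la)$ with continuous scalar functions $\kappa_a,\kappa_\la$ on $\{\la>0\}$. Then $\kappa_a>\kappa_\la$. Consequently $W$ is a strictly increasing function of $\la$ on $\{|z|=1,\ \la\ge0\}$.
\end{lemma}

See Appendix \ref{app:W} for the proof. Next, fix a smooth $\tilde\chi$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $\chi_{d,l}:=\tilde\chi((x_1-d)/l)$ and $P_l:=\tilde\chi(-i\partial_1/l-1)$.

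\begin{lemma}[Estimate in a half-space]\label{lem:half}
Let $v\in C([t_1,t_2],H^1)$ satisfy $|iv_t+\Delta v|\le\cW|v|$ in $\{x_1>d_0\}$, where $\|\cW(t)\|_{L^{r_0}+L^\infty}\le C_0$. Assume that $t_2-t_1$ is small in terms of $C_0$. Put $X(d):=\|1_{x_1>d}v\|_{S([t_1,t_2])}$ and $Y:=\|1_{x_1>d_0}v\|_{L^1L^2}$. Then for $d\ge d_0$ and $l>0$,
\begin{align}
X(d+2l)&\le2^{-8}X(d)+C\big(\|1_{x_1>d}v(t_1)\|_2+\|P_l\chi_{d,l}v(t_2)\|_2+(l^{-4}+l^{-7})Y\big),\label{half1}\\
X(d_0+l)&\le C_l\big(\|1_{x_1>d_0}v(t_1)\|_2+\|1_{x_1>d_0}v(t_2)\|_2+Y\big).\label{half2}
\end{align}
\end{lemma}

See Appendix \ref{app:half} for the proof.

\section{Construction of a blow-up profile}\label{sec:profile}
The parameters are $\theta=(z,w,\gamma)$, where $z=(a,\la)$ with $\la>0$, and $w=(w_a,w_\la)$ is a velocity for $z$. With $y:=(x-a)/\la$, put
\[
\cT_\theta v(x):=\la^{-\frac N2}v(y)e^{i(\gamma+\frac\la2w_a\cdot y+\frac\la4w_\la|y|^2)},\qquad h:=\la\big(|w|^2+|z|^{-2\sigma}\big)^{1/2}.
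\]
For functions of $(z,w,y)$, let $D=(\la\partial_a-\nabla_y,\ \la\partial_\la-y\cdot\nabla_y)$. This is $\la\partial_z$ at fixed $x$, so it does not differentiate the singularity of $V$. Put $\zeta:=|x|/\la=|y+a/\la|$. We write $g=O_m(\vartheta)$ if for all multi-indices $\alpha,\beta$ there is $C$ with
\[
|D^\alpha(\la^{-1}\partial_w)^\beta g|\le Ch^{m-|\beta|}\jy^CQ(y)\,\vartheta .
\]
Let $\cZ^m$ be the class of $g=O_m(1+\zeta^{-2\sigma})$. Let $\cY^m$ be the class of $g=O_m(1)$ with $\nabla g=O_m(1+\zeta^{-\sigma})$ and $\Delta g\in\cZ^m$. Let $\cX^m$ be the class of scalar functions of $(z,w)$ whose corresponding derivatives are $O(h^{m-|\beta|})$. Elements of $\cY^m$ lie in $H^1$. Elements $g$ of $\cZ^m$ lie in $H^{-1}\cap L^{r_1'}$, and $\zeta g\in L^2$. We need three facts.

(a) $\la^2V\cY^m\subset\cZ^{m+2}$. Indeed $\la^2|V|\lesssim h^2\langle a/\la\rangle^{2\sigma}\zeta^{-2\sigma}\lesssim h^2\jy^{2\sigma}(1+\zeta^{-2\sigma})$.

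(b) If $g\in\cZ^m$ is real and orthogonal to $\ker L_\pm$, then the solution of $L_\pm\tilde g=g$ orthogonal to the kernel lies in $\cY^m$. Indeed, $\tilde g$ is bounded in $H^1$ by the $H^{-1}$-norm of $g$, and $\tilde g=(1-\Delta)^{-1}(g+cQ^{4/N}\tilde g)$. The operator $(1-\Delta)^{-1}$ preserves bounds of the form $\jy^Ce^{-|y|}$, with a larger $C$. Locally it maps $\zeta^{-2\sigma}$ to a bounded function with gradient $O(1+\zeta^{-\sigma})$. Iteration gives the pointwise bounds. The commutator $[D,L_\pm]$ is a multiple of $\Delta$ plus a potential $O(\jy Q^{4/N})$, so the derivatives follow by induction.

(c) If $g\in\cY^m$, $m\ge2$, and $\delta>0$ is small, then $|\chi(h^\delta y)g|\lesssim hQ$, and $(1-\chi(h^\delta y))g$ lies in every $\cY^{m'}$.

\begin{proposition}\label{prop:profile}
Let $K\ge4$. For small $h$ there are $O(N)$-equivariant functions $P(z,w;y)$ and $\Gamma(z,w)$ with
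\[
P-Q\in\cY^2,\quad\im P\in\cY^3,\quad|P-Q|\le Q/2,\quad\|P\|_2^2-M\in\cX^K,\quad\la^3(\Gamma-\Gamma^0)\in\cX^4,
\]
such that $U(\theta):=\cT_\theta P$ and $\cF(\theta):=(w,\Gamma,\la^{-2}+\frac14|w_a|^2)$ satisfy
\begin{equation}\label{Ueq}
i\cF\cdot\partial_\theta U+\Delta U+VU+f(U)=\Psi,\qquad\Psi=\la^{-2}\cT_\theta\Psi_0,\quad\Psi_0\in\cZ^K.
\end{equation}
Moreover $E_U(z,w):=E(U(\theta))$ satisfies
\begin{equation}\label{EU}
\la^2\big(E_U-\tfrac18|w|^2+\tfrac12W\big)\in\cX^4,\qquad|\cF\cdot\partial_\theta E_U|\lesssim\la^{-4}h^K.
\end{equation}
\end{proposition}

\begin{proof}
We follow the slow modulation method of \cite{RS,LMR,M1}. A direct calculation gives
\[
\Psi_0=i\mathcal DP+\Delta P-P+f(P)+\Big(\la^2V-\frac{\la^3}2\Gamma_a\cdot y-\frac{\la^3}4\Gamma_\la|y|^2\Big)P,
\]
where $\mathcal D:=\la w\cdot D+\la(w_a+w_\la y)\cdot\nabla+\la^2\Gamma\cdot\partial_w$ is $\la^2$ times the derivative along $\cF$ at fixed $y$. We have $\mathcal DQ=0$. If $\la^3\Gamma\in\cX^2$, then $\mathcal D$ maps $\cY^m$ to $\cZ^{m+1}$ and $\cX^m$ to $\cX^{m+1}$. Also $f(P)=Q^{1+4/N}f(P/Q)$, and $f$ is smooth near $1$.

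We obtain by induction on even $m$ the property
\[
\re\Psi_0\in\cZ^m,\qquad\im\Psi_0\in\cZ^{m+1},\qquad\|P\|_2^2-M\in\cX^m.
\]
For $m=2$ it holds with $P=Q$ and $\Gamma=0$, by (a). Assume it for $m$, and solve
\[
L_+P'=\re\Psi_0-\Big(\frac{\la^3}2\Gamma'_a\cdot y+\frac{\la^3}4\Gamma'_\la|y|^2\Big)Q,\qquad(P',\nabla Q)_2=0,\qquad2(P',Q)_2=M-\|P\|_2^2.
\]
Solvability fixes $\Gamma'_a$. Since $-2(P',Q)_2=(L_+P',\Lambda Q)_2$ and $(|y|^2Q,\Lambda Q)_2=-M_2$, the last condition fixes $\Gamma_\la'$. By (b), $P'\in\cY^m$ and $\la^3\Gamma'\in\cX^m$. For $m=2$, integration by parts gives $\Gamma'=\Gamma^0$. Replace $(P,\Gamma)$ by $(P+\chi(h^\delta y)P',\Gamma+\Gamma')$. Then $\re\Psi_0\in\cZ^{m+2}$, $\im\Psi_0\in\cZ^{m+1}$ and $\|P\|_2^2-M\in\cX^{m+2}$.

The identity $(\Psi_0,iP)_2=\frac12\mathcal D\|P\|_2^2$ now shows that $(\im\Psi_0,Q)_2\in\cX^{m+3}$. Solve $L_-P''=\im\Psi_0-M^{-1}(\im\Psi_0,Q)_2Q$ with $P''\in\cY^{m+1}$ orthogonal to $Q$, and add $i\chi(h^\delta y)P''$ to $P$. This gives the property for $m+2$. By (c), the bound $|P-Q|\le Q/2$ is preserved.

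Finally,
\[
\la^2E_U=E_c(P)+\frac\la2\int(w_a+w_\la y)\cdot j(P)+\frac{\la^2}8\int|w_a+w_\la y|^2|P|^2-\frac{\la^2}2\int V|P|^2 .
\]
Since $Q$ is a critical point of $E_c+\frac12\|\cdot\|_2^2$, we have $E_c(P)\in\cX^4$. The second term is in $\cX^4$ because $\im P\in\cY^3$. This proves the first part of \eqref{EU}. The second follows from $\cF\cdot\partial_\theta E_U=-(\Psi,\cF\cdot\partial_\theta U)_2$.
\end{proof}

From now on, $K'$ denotes exponents of the form $cK-C$, where $c,C>0$ depend only on $N$ and $\sigma$. It may change from line to line. Finitely many such exponents occur, and $K$ is fixed so that all of them are large. Implicit constants may depend on $K$ and on the solution.

\section{Approximate blow-up law}\label{sec:law}
We distinguish three regimes for a curve $\theta(t)$ as $t\searrow0$. The last two occur only for $V>0$.
\begin{itemize}
\item[(R1)] $|z-(x_0,0)|\lesssim t$ for some $x_0\ne0$, and $w=(z-(x_0,0))/t+o(1)$.
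\item[(R2)] $\la\approx|z|\approx t^p$, and $w=pz/t+o(t^{p-1})$.
\item[(R3)] $\la=o(t^p)$, $|a|=(c_{\rm III}+o(1))t^p$, and $w=pz/t+o(t^{p-1})$.
\end{itemize}
We define a distance, a speed and a dilation rate by
\[
(\rr,\sv,k):=(1,1,0)\ \text{ in (R1)},\qquad(\rr,\sv,k):=(t^p,t^{p-1},p/t)\ \text{ in (R2) and (R3)}.
\]
Then $|z|\approx\rr$, $|w|\lesssim\sv$ and $h\approx\la\sv\lesssim t^{2p-1}$. In particular $\la^{-1}+t^{-1}\lesssim h^{-C}$. By Proposition \ref{prop:profile},
\begin{equation}\label{Gerr}
|\Gamma-\Gamma^0|\lesssim\la\sv^4,\qquad|\partial_z(\Gamma-\Gamma^0)|\lesssim\sv^4,\qquad|\partial_w\Gamma|\lesssim\la\sv^3 .
\end{equation}
Since $t^2\sv^4\to0$, \eqref{tidal} gives
\begin{equation}\label{tidal2}
\Gamma_\la=O(\la)\ \text{ in (R1)},\qquad\Gamma_\la=(q(q-1)+o(1))\la/t^2\ \text{ in (R3)}.
\end{equation}

An \emph{approximate trajectory} is a $C^1$ curve in one of the regimes with $|\dot\theta-\cF(\theta)|\lesssim h^{K'}$. In (R3) we also require $tw_\la/\la\ge p-o(1)$. By \eqref{EU}, $E_U=E_0+O(t^{K'})$ along such a curve, for some $E_0\in\R$. Below, $\epsilon$ denotes small positive exponents.

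\begin{lemma}\label{lem:asy}
Let $\theta$ be an approximate trajectory. In (R1), $w\to(v,\ell)$ with $\ell>0$. In (R2) and (R3),
\[
|z-z_*t^p|+t|w-pz_*t^{p-1}|\lesssim t^{p+\epsilon},
\]
where $z_*=(0,c_{\rm II})$ in (R2), and $z_*=(c_{\rm III}\omega,0)$ with $|\omega|=1$ in (R3). In (R3), moreover, $\la=\ell t^q(1+O(t^\epsilon))$ with $\ell>0$, and $tw_\la/\la\to q$.
\end{lemma}

We call $(x_0,v,\ell)$, $E_0$ and $(E_0,\omega,\ell)$, respectively, the \emph{data} of the trajectory.

\begin{proof}
In (R1), $\dot w$ is bounded, so $w$ converges. Also $|\dot\la|+|\dot w_\la|\lesssim\la+|w_\la|$. If $\ell=0$, Gronwall's lemma would give $\la\equiv0$.

In (R2), every limit of $t_n^{-p}z(t_n\tau)$ as $t_n\to0$ has the form $z_*\tau^p$ with $\la_*>0$, and solves $\ddot z=\Gamma^0(z)$. Thus $\Gamma^0(z_*)=-p(1-p)z_*$. By Lemma \ref{lem:W}, $\kappa_a(z_*)>\kappa_\la(z_*)=p(1-p)$. Hence $a_*=0$, and then $\la_*=c_{\rm II}$. The vector $Y=(z-z_*t^p,\,tw-pz_*t^p)$ is $o(t^p)$ and satisfies
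\[
t\dot Y=(\mathbb A+o(1))Y+O(t^{p+\epsilon}),\qquad\mathbb A:=\begin{pmatrix}0&1\\ d\Gamma^0(z_*)&1\end{pmatrix}.
\]
The eigenvalues $\mu$ of $\mathbb A$ are those for which $\mu(\mu-1)$ is an eigenvalue of $d\Gamma^0(z_*)$. By homogeneity, the direction $z_*$ gives $\mu=p-1$ and $\mu=2-p$. The directions of $a$ give $\mu(1-\mu)=\kappa_a(z_*)>p(1-p)$, so $\re\mu<p$. No eigenvalue has real part $p$. The exponential dichotomy in the variable $\log t$ gives $Y=O(t^{p+\epsilon})$.

In (R3), $\beta:=tw_\la/\la\ge p-o(1)$ satisfies $\beta+q-1\approx1+\beta$. By \eqref{tidal2},
\begin{equation}\label{riccati}
t\dot\beta=-(\beta+q-1)(\beta-q+o(1)).
\end{equation}
Suppose that $|\beta-q|\ge\delta$ at arbitrarily small times. As $t$ decreases, $\beta$ would then either blow up at a positive time or fall below $p-\delta$. So $\beta\to q$, and $\la/|a|\lesssim t^\epsilon$. Therefore $\dot w_a=2\nabla V(a)+O(t^{p-2+\epsilon})$. Integration gives
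\[
\tfrac14|w_a|^2=V(a)+O(t^{2p-2+\epsilon}),\qquad|a\wedge w_a|\lesssim t^{2p-1+\epsilon},
\]
where we used that $a\wedge w_a\to0$. Hence $\frac d{dt}|a|=2|a|^{-\sigma}(1+O(t^\epsilon))$ and $|\frac d{dt}(a/|a|)|\lesssim t^{\epsilon-1}$. This gives the claims on $a$ and $w_a$. The error in \eqref{riccati} is now $O(t^\epsilon)$. So $\beta=q+O(t^\epsilon)$, and the claim on $\la$ follows.
\end{proof}

\begin{lemma}\label{lem:ode}
For all data there is an exact solution $\bar\theta$ of $\dot\theta=\cF(\theta)$ with these data. In (R2) it can be taken with $\bar a=\bar w_a=0$. Every approximate trajectory with the same data satisfies $\theta-\bar\theta=(0,0,\gamma_0)+O(t^{K'})$ for some constant $\gamma_0$.
\end{lemma}

\begin{proof}
In (R1), $\Gamma$ is Lipschitz continuous up to $\la=0$ by \eqref{Gerr}. The claims on $(z,w)$ follow from the Cauchy--Lipschitz theorem and Gronwall's lemma.

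\emph{Existence in (R3).} By equivariance we may take $a=r\omega$. Let $t_n\to0$. At $t_n$, prescribe $r=c_{\rm III}t_n^p$, $\la=\ell t_n^q$ and $w_\la=q\ell t_n^{q-1}$, and choose $\dot r>0$ so that $E_U=E_0$. As long as $r,\dot r,\la,\dot\la$ stay within a factor $2$ of their expected values, \eqref{EU} gives $E_U=E_0+O(t^{K'})$ and $\dot r=2r^{-\sigma}(1+O(t^\epsilon))$. Hence $r=c_{\rm III}t^p(1+O(t^\epsilon))$. Then \eqref{riccati} holds with an error $O(t^\epsilon)$, so $\beta=q+O(t^\epsilon)$ and $\la=\ell t^q(1+O(t^\epsilon))$. The bounds therefore hold on $[t_n,t_0]$, uniformly in $n$. A subsequence converges to the required solution. In (R2) we argue in the same way with $a=w_a=0$, using \eqref{EU} for $\dot\la$.

\emph{Uniqueness in (R2) and (R3).} By Lemma \ref{lem:asy} and \eqref{Gerr}, $Y:=(z-\bar z,\,t(w-\bar w))$ satisfies
\[
t\dot Y=(\mathbb A+O(t^\epsilon))Y+O(t^{K'}),\qquad Y=O(t^{p+\epsilon}).
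\]
In (R3), the eigenvalues of $\mathbb A$ are $p-1,2-p$ in the direction $z_*$, then $p,1-p$ in the other directions of $a$, and $q,1-q$ in the direction of $\la$. So in both regimes the eigenvalues with real part greater than $p$ are among $2-p$ and $q$, and they are semisimple. Each use of the variation of constants formula improves the order of $Y$ by a fixed amount, until an eigenmode appears. Thus either $Y=O(t^{K'})$, or $Y=t^\mu(\xi,\mu\xi)+o(t^\mu)$ for one of these eigenvalues $\mu$ and an eigenvector $\xi\neq0$ of $d\Gamma^0(z_*)$.

Assume the latter. In (R3), $\la-\bar\la=o(t^q)$ forces the $\la$-component of $\xi$ to vanish. So in both regimes $\mu=2-p$, and $\xi$ is a multiple of $z_*$. But then \eqref{EU} gives
\[
E_U(z,w)-E_U(\bar z,\bar w)\to\tfrac14p(2-p)\langle z_*,\xi\rangle-\tfrac14\langle\Gamma^0(z_*),\xi\rangle=\tfrac14p(3-2p)\langle z_*,\xi\rangle\ne0 .
\]
This contradicts the equality of the data. Finally, in all regimes $\dot\gamma-\dot{\bar\gamma}=O(t^{K'})$.
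\end{proof}

\section{Uniformity estimates for decomposition}\label{sec:dec}
In this section and the next, $u$ is an arbitrary minimal-mass blow-up solution. We write $E=E(u)$, $E_c=E_c(u(t))$ and $\Pi=\int V|u|^2$, so that $E_c=E+\Pi/2$.

\begin{lemma}[The blow-up point]\label{lem:point}
We have $u(t)\in\Sigma^1$, and there is $x_0\in\R^N$ with $\||x-x_0|u(t)\|_2\to0$. If $x_0\ne0$, then $E_c$ is bounded and $\||x-x_0|u(t)\|_2\lesssim t$. If $V<0$, then $x_0\neq0$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:var} (ii) to $u(t)$. Then $\la\to0$ and $E_c\lesssim1+|z|^{-2\sigma}$, so $\|\eps\|_{H^1}\lesssim\la^{1-\sigma}$. Hence the mass concentrates at $a(t)$. By the choice of $s_0$, $u$ is bounded in $L^{s_0}(|x-a(t)|>1/2)$. If $V<0$, then $E_c\ge0$ bounds $|\Pi|$, so $|a(t)|\gtrsim1$.

Suppose that $|a(t_n)|\ge2\delta>0$ for some $t_n\to0$. Put $\psi_n:=\min\{|x-a(t_n)|,\delta\}$. As long as $\int\psi_n|u|^2\le M\delta/2$, we have $|a(t)|\ge\delta$. So $E_c$ is bounded, and $|\frac d{dt}\int\psi_n|u|^2|\le C_\delta$ by Lemma \ref{lem:var} (i). Therefore $\sup_{t\le t_n}\int\psi_n|u|^2\to0$, and $a(t)\to x_0\ne0$. We now argue as in \cite{Me2}. Take bounded functions $\psi_R\nearrow|x-x_0|^2$ with $|\nabla\psi_R|^2\lesssim\psi_R$. Then $(\int\psi_R|u|^2)^{1/2}$ has bounded derivative, uniformly in $R$, and tends to $0$ as $t\to0$. This proves the lemma in this case.

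Otherwise $a(t)\to x_0=0$. Apply Lemma \ref{lem:half} to $u$ on $[t_1,t_0]$, with $d_0=1$ and $\cW=|V|+|u|^{4/N}$. By \eqref{half2}, $X(2)$ is bounded uniformly in $t_1$. Let $t_1\to0$ in \eqref{half1}, with $d=2^n$ and $l=2^{n-1}$. Since $\|[P_l,\chi_{d,l}]\|_{L^2\to L^2}\lesssim l^{-2}$, we get on $(0,t_0]$
\[
X(2^{n+1})\le2^{-8}X(2^n)+C\big(\|P_{2^{n-1}}u(t_0)\|_2+4^{-n}\big).
\]
As $u(t_0)\in H^1$, it follows that $\sum4^nX(2^n)^2<\infty$. The same holds in each direction $\pm x_j$. Thus $\sup_t\int_{|x|>R}|x|^2|u|^2\to0$ as $R\to\infty$, which proves the claim.
\end{proof}

\begin{lemma}[Blow-up at the origin]\label{lem:origin}
Let $x_0=0$, and let $z$ be given by Lemma \ref{lem:var} (ii) for $\hat u:=ue^{-ip|x|^2/4t}$. Then $\|xu\|_2\approx|z|\approx t^p$ and $E_c(\hat u)=o(t^{2p-2})$. Moreover, either $\la\approx t^p$, or $\la=o(t^p)$ and $|a|/t^p\to c_{\rm III}$.
\end{lemma}

\begin{proof}
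\emph{Step 1.} Put $I:=\|xu\|_2^2$. By \eqref{virial} and Jensen's inequality,
\[
\ddot I=16E+8(1-\sigma)\Pi\gtrsim I^{-\sigma}.
\]
As $I\to0$, this gives $\dot I>0$ and $\dot I^2\gtrsim I^{1-\sigma}$. Sundman's function $H:=I^\sigma(\frac{\dot I^2}{32I}-E)$ satisfies
\[
\dot H=(1-\sigma)I^{\sigma-1}\dot I\Big(E_c-\frac{\dot I^2}{32I}\Big)\ge0
\]
by Lemma \ref{lem:var} (i). So $H$ has a finite positive limit as $t\to0$. Hence $I/t^{2p}\to c_0>0$ and $t\dot I/I\to2p$. By \eqref{gauge},
\begin{equation}\label{ehat}
\hat e(t):=t^{2-2p}E_c(\hat u)=t^{2-2p}\Big(E_c-\frac{\dot I^2}{32I}\Big)+o(1)=\frac12t^{2-2p}\Pi-\frac{p^2c_0}8+o(1).
\end{equation}
The integrability of $\dot H$ therefore gives $t^{-1}\int_t^{2t}\hat e\to0$.

The uncertainty principle gives $\la\lesssim t^p$, and Hardy's inequality gives $\Pi\lesssim\la^{-2\sigma}$. So the remainder in Lemma \ref{lem:var} (ii) satisfies $\|\eps\|_{H^1}^2\lesssim t^{4p-2}$. Comparing with $I$, we obtain $|z|\lesssim t^p$.

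\emph{Step 2.} We show that $I=|z|^2+o(t^{2p})$. For $t\in[t_1,2t_1]$, put $Y(t):=\int|x|^2(1-\chi(x/\sqrt{t_1}))|u|^2$. Since $p>\frac12$, the soliton is $O(t^{10})$ in $H^1(|x|\ge\sqrt{t_1})$. So in this region
\[
\|u\|_2^2\lesssim t^{4p-2}=o(t^{2p-1}),\qquad\|\nabla\hat u\|_2^2+\int F(u)\lesssim t^{2p-2}(\hat e+o(1)),\qquad V=o(t^{2p-2}).
\]
Express $\nabla u$ through $\nabla\hat u+\frac{ipx}{2t}\hat u$ in the mass identity and in \eqref{virial}. This gives
\[
t\dot Y=2pY+O(t^{2p})(\hat e^{1/2}+o(1)),\qquad t^2\ddot Y=2p^2Y+O(t^{2p})(\hat e+\hat e^{1/2}+o(1)).
\]
The functions $t_1^{-2p}Y(t_1\tau)$ are thus bounded in $W^{2,1}(1,2)$. Each of their limits as $t_1\to0$ solves both $\tau y'=2py$ and $\tau^2y''=2p^2y$. It vanishes because $p\ne1$. So $Y=o(t^{2p})$. In the region $|x|\le2\sqrt{t_1}$, the remainder has variance $O(t^{4p-1})=o(t^{2p})$, and the soliton has variance $|z|^2+o(t^{2p})$. The claim follows.

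\emph{Step 3.} Now $|z|^2/t^{2p}\to c_0$. Lemma \ref{lem:var} (ii) and \eqref{ehat} give $\Pi=W(z)(1+o(1))$. For bounded Lipschitz $\psi$,
\[
\Big|\frac d{dt}\int\psi(x/t^p)|u|^2\Big|=2t^{-p}\Big|\int\nabla\psi(x/t^p)\cdot j(\hat u)\Big|\lesssim\frac{\hat e^{1/2}}t .
\]
The left integral equals $\int\psi((a+\la y)/t^p)Q^2dy+o(1)$, and such integrals determine $z/t^p$. Hence the oscillation of $z/t^p$ on $[t,2t]$ tends to $0$. By \eqref{ehat}, so does that of $\hat e$. Since its mean tends to $0$, we get $\hat e\to0$ and $W(z/t^p)\to p^2c_0/4$. By Lemma \ref{lem:W}, $\la/t^p$ converges. If the limit is $0$, then $c:=\lim|a|/t^p$ satisfies $Mc^2=c_0$ and $Mc^{-2\sigma}=p^2c_0/4$. So $c=c_{\rm III}$.
\end{proof}

\begin{lemma}[Blow-up at a regular point]\label{lem:regular}
Let $x_0\neq0$ and $\psi:=|x-x_0|^2\chi(4(x-x_0)/|x_0|)$. Then $E_c(ue^{-i\psi/4t})\to0$.
\end{lemma}

\begin{proof}
\emph{Step 1.} We show that $u\to0$ in $H^1(|x-x_0|>r)$ for each $r>0$. It suffices to treat half-spaces. Let $\chi_s$ be a cut-off in $x_1$, equal to $1$ on $\{(x-x_0)_1>s\}$ and supported in $\{(x-x_0)_1>s/2\}$. By Lemmas \ref{lem:var} and \ref{lem:point}, $\chi_su$ is bounded in $H^1$ and is $O(t)$ in $L^2$. Also $(i\partial_t+\Delta+V)(\chi_su)$ is bounded in $L^2+L^{r_1'}$. So $J_\tau(t):=u(t+\tau)-u(t)$ satisfies
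\begin{equation}\label{Jtau}
\chi_sJ_\tau(t)=(e^{i\tau(\Delta+V)}-1)\chi_su(t)+O_{L^2}(\tau^{1/q_1'}),\qquad1/q_1'>1/2 .
\end{equation}
Fix a small $t_2$. By the spectral theorem, $\tau\mapsto\|\chi_sJ_\tau(t)\|_2$ is bounded in $L^2((0,t_2),\tau^{-2}d\tau)$, uniformly in $t\le t_2$. The function $J_\tau$ satisfies the hypothesis of Lemma \ref{lem:half}, with $\cW=|V|+C|u(t)|^{4/N}+C|u(t+\tau)|^{4/N}$. Letting $t_1\to0$ in \eqref{half2}, we get
\[
\sup_{t\le t_2}\|\chi_{4r}J_\tau(t)\|_2\lesssim\|\chi_ru(\tau)\|_2+\|\chi_rJ_\tau(t_2)\|_2+\int_0^{t_2}\|\chi_rJ_\tau(t)\|_2dt .
\]
The right side lies in $L^2(\tau^{-2}d\tau)$. By \eqref{Jtau},
\[
\sup_{t\le t_2}\int_0^{\tau_0}\|(e^{i\tau(\Delta+V)}-1)\chi_{4r}u(t)\|_2^2\frac{d\tau}{\tau^2}\to0\qquad(\tau_0\to0).
\]
This integral controls the quadratic form of $-\Delta-V$ on the spectral part of $\chi_{4r}u(t)$ above $1/\tau_0$. On the remaining part the form is $O(t^2/\tau_0)$. So $\chi_{4r}u\to0$ in $H^1$.

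\emph{Step 2.} We have $E_c\to E_\infty:=E+\frac M2V(x_0)$. Put $I_\psi:=\int\psi|u|^2$. By \eqref{virial} and Step 1, $\ddot I_\psi\to16E_\infty$. Also $I_\psi\to0$ and $\dot I_\psi\to0$. So $\dot I_\psi=16E_\infty t+o(t)$ and $I_\psi=8E_\infty t^2+o(t^2)$. Step 1 and the mass identity give $\|u\|_{L^2(|x-x_0|>r)}=o(t)$. Hence $\|u\nabla\psi\|_2^2=4I_\psi+o(t^2)$. By \eqref{gauge},
\[
E_c(ue^{-i\psi/4t})=E_c-\frac{\dot I_\psi}{8t}+\frac{I_\psi}{8t^2}+o(1)\to E_\infty-2E_\infty+E_\infty=0.\qedhere
\]
\end{proof}

Fix a smooth radial $\phi$ with $\phi=|y|^2/2$ for $|y|\le1$, such that $\phi''$ is positive, nonincreasing, and equal to $cr^{-1-1/N}$ for $r\ge2$. Then $\jy^{-1-1/N}\lesssim\nabla^2\phi\le1$ and $|\nabla^j\phi|\lesssim\jy^{1-j}$ for $j\ge1$. Define the gradient field
\[
\bv_0:=0\ \text{ in (R1)},\qquad\bv_0:=\frac xt-\frac{1-p}{\sqrt t}\nabla\phi\Big(\frac x{\sqrt t}\Big)\ \text{ in (R2) and (R3)}.
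\]
Then $\nabla\bv_0\ge k$, and $\bv_0=kx$ for $|x|\le\sqrt t$. Also $|\partial_t\bv_0+\bv_0\cdot\nabla\bv_0|\lesssim t^{-3/2}$. For $\eta=\cT_\theta\eps$, put
\[
\cN:=\|\nabla_{\bv_0}\eta\|_2^2+\la^{-2}\|\eta\|_2^2,\qquad\nu^2:=\|\eps\|_2^2+\int e^{-\frac{|y|}{10N}}|\nabla\eps|^2 .
\]
In each regime $\nu^2\lesssim\la^2\cN$. Let
\[
Z:=(-\nabla Q,\,-\Lambda Q,\,\tfrac i2yQ,\,\tfrac i4|y|^2Q,\,iQ),\qquad Z^*:=(yQ,\,|y|^2Q,\,i\nabla Q,\,i\Lambda Q,\,i\rho).
\]
The matrix of the products $(Z_j,Z_l^*)_2$ is triangular and invertible. Moreover
\begin{equation}\label{tangent}
(\la\partial_z,\la^{-1}\partial_w,\partial_\gamma)U\in\cT_\theta(Z+\cY^1).
\end{equation}

\begin{proposition}[Decomposition]\label{prop:dec}
There is a $C^1$ curve $\theta(t)$, in one of the three regimes, such that
\[
u=U(\theta)+\eta,\qquad\eta=\cT_\theta\eps,\qquad(\eps,Z^*)_2=0,\qquad\cN\lesssim\sv^2 .
\]
In (R1), $\cN\to0$. The pair $(a,\la)$ is a core of $u$.
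\end{proposition}

\begin{proof}
If $x_0=0$, take $z$ from Lemma \ref{lem:origin} and $w=pz/t$. If $x_0\neq0$, take $z$ from Lemma \ref{lem:var} (ii) for $ue^{-i\psi/4t}$, and $w=(z-(x_0,0))/t$. With a suitable phase, this gives a curve $\theta_0$ in one of the regimes such that $\eta_0:=u-\cT_{\theta_0}Q$ satisfies $\|\eta_0\|_2=o(h)$.

If $x_0\ne0$, then $\|\nabla\eta_0\|_2=o(1)$, because $|\nabla\psi|/t\lesssim1/\la$. If $x_0=0$, then $\|\nabla_{kx}\eta_0\|_2=o(\sv)$ and $\|x\eta_0\|_2\lesssim t^p$, so $\|\nabla_{\bv_0}\eta_0\|_2\lesssim\sv$.

By \eqref{tangent} and the implicit function theorem, we obtain the orthogonality by changing $(z/\la,\la w,\gamma)$ by $o(h)$. This preserves the regime and the estimates. The solution $\theta$ is unique modulo $2\pi$ in a neighbourhood of fixed size in these coordinates. Since $u\in C^1(H^{-1})$, it is $C^1$ in $t$. Finally, the core of $u$ given by Lemma \ref{lem:var} (ii) differs from $(a,\la)$ by $o(\la)$.
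\end{proof}

In particular $\nu\lesssim h$. Put $\mu:=\dot\theta-\cF(\theta)$ and $\Mod:=(\la\mu_z,\la^3\mu_w,\la^2\mu_\gamma)$. Put also
\[
G:=F(U+\eta)-F(U)-\re f(U)\bar\eta,\qquad n:=\partial_\eta G=f(U+\eta)-f(U),\qquad R:=\partial_UG=n-df(U)\eta .
\]
By \eqref{Ueq},
\begin{equation}\label{etaeq}
i\eta_t+\Delta\eta+V\eta+n=-\Psi-i\mu\cdot\partial_\theta U .
\end{equation}
Write $R=\la^{-2}\cT_\theta R_0$. Since $|P|\approx Q$, we have $|R_0|\lesssim Q^{4/N-1}|\eps|^2$ if $N\ge4$. If $N\le3$, we must add $|\eps|^{1+4/N}$. By the Sobolev inequality on unit balls,
\begin{equation}\label{Rest}
|(R_0,g)_2|\lesssim\nu^2\quad\text{if }|g|\le\jy^CQ(1+\zeta^{-\sigma}),\qquad|(\eps,g)_2|\lesssim h^m\nu\quad\text{if }g\in\cZ^m .
\end{equation}

\begin{lemma}[Modulation equations]\label{lem:mod}
We have $|\Mod|+|(\eps,Q)_2|\lesssim h\nu+h^K$, and
\begin{equation}\label{wla}
\frac{M_2}4\la^3(\dot w_\la-\Gamma_\la)=\|\eps\|_2^2-(R_0,\Lambda Q)_2+O(h^2\nu+h^K).
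\end{equation}
\end{lemma}

\begin{proof}
Conservation of mass gives $2(\eps,Q)_2=-\|\eps\|_2^2+O(h^2\nu+h^K)$. In the variable $y$, \eqref{etaeq} reads
\[
i\la^2\eps_t=\cL\eps-R_0-i\Mod\cdot Z+\mathcal O .
\]
The remainder $\mathcal O$ consists of $\Psi_0$, of $(df(P)-df(Q))\eps$, of $\eps$ times the potential in the formula for $\Psi_0$, and of $\Mod$ times terms that are linear in $\eps$ or belong to $\cY^1$. Hence $(\mathcal O,iZ^*)_2=O(h^2\nu+(h+\nu)|\Mod|+h^K)$.

Pair the equation with $iZ^*$. The left side gives $0$. Each component of $\cL(iZ^*)$ is a multiple of $Q$ or of a component of $Z^*$. With \eqref{Rest} this yields
\begin{equation}\label{modgen}
|\Mod|\lesssim|(\eps,Q)_2|+h^2\nu+\nu^2+h^K .
\end{equation}
The pairing with $\Lambda Q$ gives \eqref{wla}.
\end{proof}

\section{Modified energy function}\label{sec:energy}
In this section $\ee$ denotes any nonnegative quantity that is $O(1)$ in (R1) and $o(1/t)$ in (R2) and (R3). For example, $\sv^2$ and $|w-kz|/\rr$ are of this kind.

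We use a velocity field which follows the soliton but vanishes at the singularity of $V$. In (R2) let $\bv:=\bv_0$. In (R1) and (R3), fix $c>0$ with $|a|\ge4c\rr$ and a large constant $A$. Put $\phi_A:=A^2\phi(\cdot/A)$ and
\[
\chi_*:=\chi\Big(\frac{x-a}{c\rr}\Big),\quad\bm:=\chi_*\nabla\phi_A(y),\quad B:=w_\la-k\la,\quad\bv:=\bv_0+\chi_*(w_a-ka)+B\bm .
\]
Since $|\dot z|\lesssim\sv$ and $|\dot w|\lesssim\sv^2/\la$, in all regimes
\begin{equation}\label{vprop}
|\bv-\bv_0|\lesssim\sv,\qquad|\bv|\lesssim\frac\sv\rr|x|\lesssim\sv\jy,\qquad\la|\bv_t+\bv\cdot\nabla\bv|\le\ee .
\end{equation}
Define
\[
\cH:=\frac12\|\nabla_\bv\eta\|_2^2+\frac1{2\la^2}\|\eta\|_2^2-\frac12\int V|\eta|^2-\int G-(\Psi,\eta)_2 .
\]
The last term compensates for the lack of regularity of $\Psi$. In (R1) and (R3) define also $\cM:=\int\bm\cdot j(\eta)$ and
\[
\cQ:=\frac{\|\eta\|_2^2}{\la^3}+\int\Big(\nabla\bm(\nabla\eta,\nabla\eta)-\frac14\Delta\dv\bm\,|\eta|^2-\frac2N\dv\bm\,G\Big)+(R,\Lambda_{\bm-y}U)_2 .
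\]
Here $y$ is the field $(x-a)/\la$, and derivatives are taken in $x$. In (R2) we put $B=\cQ=0$. Clearly $|\cM|\lesssim\la\cN$ and $|\cQ|\lesssim\cN/\la$.

\begin{lemma}[Coercivity]\label{lem:coer}
We have $c\cN-h^{K'}\le\cH\le C\cN+h^{K'}$. In (R1) and (R3), if $A$ is large in terms of $N$, then
\[
\cQ\ge c\la^{-3}\nu^2-C\cN/\rr-h^{K'}.
\]
\end{lemma}

\begin{proof}
The function $G$ differs from $\frac12\re(\bar\eta\,df(U)\eta)$ by $O(|\eta|^{2+4/N})$, and in addition by $O(|U|^{4/N-1}|\eta|^3)$ if $N\le3$. The integrals of these errors are $o(\cN)$, and so is $\int|V||\eta|^2$. Write $\bv_0=2\nabla\Theta$. After rescaling and a constant rotation, $e^{-i\Theta}\eta$ equals $\eps$ times a phase that is $O(h\jy^2)$. Its products with $Q$ and $Z^*$ are therefore $O(h\nu+h^K)$. So \eqref{coer} gives the bounds on $\cH$.

For $\cQ$, put $\tilde\eps(y):=\la^{N/2}e^{-i\gamma}\eta(a+\la y)$, which has the same almost orthogonality. Put
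\[
\mathcal B:=\{|y|\le c\rr/\la\},\qquad\mathcal K:=\|\tilde\eps\|_2^2+\int_{\mathcal B}\nabla^2\phi_A(\nabla\tilde\eps,\nabla\tilde\eps).
\]
Outside $\mathcal B$ we have $|\nabla^j\bm|\lesssim\rr^{-j}$, so the integrals over that region are $O(\cN/\rr)$. Also $\nu^2\lesssim\mathcal K+\la^3\cN/\rr$, uniformly in $A\geq1$. We have $\Delta^2\phi_A=O(A^{-2})$, and $\bm=y$ for $|y|\le A$. With \eqref{Rest} we obtain
\[
\la^3\cQ\ge\mathcal K-(df(Q)\tilde\eps,\tilde\eps)_2-\Big(\frac CA+o(1)\Big)\nu^2-C\int_{\mathcal B}\Big\langle\frac yA\Big\rangle^{-1}|\tilde\eps|^{2+\frac4N}-C_A\frac{\la^3\cN}\rr .
\]
By the Gagliardo--Nirenberg inequality on unit cubes, the last integral is at most
\[
Ch^{4/N}\int_{2\mathcal B}\langle y/A\rangle^{-1}(|\nabla\tilde\eps|^2+|\tilde\eps|^2).
\]
Since $h\jy\lesssim1$ on $2\mathcal B$, we have $h^{4/N}\langle y/A\rangle^{-1}\lesssim h^{3/N}\nabla^2\phi_A$ there. So this term is $o(\mathcal K)+O(\la^3\cN/\rr)$. Finally, apply \eqref{coer} to $\chi(2y/A)\tilde\eps$. For large $A$ this gives $\mathcal K-(df(Q)\tilde\eps,\tilde\eps)_2\ge c\mathcal K-h^{K'}$, with $c$ independent of $A$.
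\end{proof}

\begin{lemma}[Derivative of $\cH$ in time]\label{lem:dH}
We have
\begin{equation}\label{dH}
\dot\cH=-\int\nabla\bv_0(\nabla_\bv\eta,\nabla_\bv\eta)-\frac k{\la^2}\|\eta\|_2^2+2k\int G-B\cQ+O(\ee\cN+h^{K'}).
\end{equation}
In particular $\dot\cH\le-2k\cH-B\cQ+\ee\cN+h^{K'}$.
\end{lemma}

\begin{proof}
Let $g$ be the right side of \eqref{etaeq}. The function $G(U,\eta)$ is gauge invariant and homogeneous of degree $2+4/N$. That is, $\re(n\,\overline{i\eta}+R\,\overline{iU})=0$ and $\re(n\bar\eta+R\bar U)=(2+4/N)G$. Using this, we obtain as for \eqref{virial}
\begin{align}
\frac d{dt}\int\bv\cdot j(\eta)&=\int\Big(\bv_t\cdot j(\eta)+2\nabla\bv(\nabla\eta,\nabla\eta)-\frac12\Delta\dv\bv|\eta|^2-\frac4N\dv\bv\,G+\bv\cdot\nabla V|\eta|^2\Big)\notag\\
&\quad+2(R,\Lambda_\bv U)_2+2(g,\Lambda_\bv\eta)_2,\label{mom}\\
\frac d{dt}\int\varphi|\eta|^2&=\int\big(\varphi_t|\eta|^2+2\nabla\varphi\cdot j(\eta)\big)+2(\varphi R,iU)_2-2(\varphi\eta,ig)_2 .\notag
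\end{align}
All terms make sense, because $|x|\Psi\in L^2$ and $\bv(0)=0$. Next, by \eqref{Ueq},
\[
\frac12\|\nabla\eta\|_2^2-\frac12\int V|\eta|^2-\int G-(\Psi,\eta)_2=E(u)-E(U)-(i\cF\cdot\partial_\theta U,\eta)_2 .
\]
Since $\cF\cdot\partial_\theta U\in C^1(H^1)$, this quantity is differentiable. Its derivative is
\[
-(R,U_t)_2-(\Psi_t,\eta)_2+(\Delta\eta+V\eta+n+\Psi,\mu\cdot\partial_\theta U)_2 .
\]
Now $\frac12\|\nabla_\bv\eta\|_2^2=\frac12\|\nabla\eta\|_2^2-\frac12\int\bv\cdot j(\eta)+\frac18\int|\bv|^2|\eta|^2$. Adding the three identities, we get
\begin{align*}
\dot\cH={}&-\int\nabla\bv(\nabla_\bv\eta,\nabla_\bv\eta)-\frac{\dot\la}{\la^3}\|\eta\|_2^2+\frac14\int\Delta\dv\bv|\eta|^2+\frac2N\int\dv\bv\,G\\
&-\Big(R,\big(\partial_t+\Lambda_\bv-\tfrac i4|\bv|^2-i\la^{-2}\big)U\Big)_2\\
&-\frac12\int(\bv_t+\bv\cdot\nabla\bv)\cdot\im\bar\eta\nabla_\bv\eta-\frac12\int\bv\cdot\nabla V|\eta|^2\\
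&-\big(-\nabla_\bv^2\eta+\la^{-2}\eta-V\eta-n,\ \mu\cdot\partial_\theta U\big)_2\\
&-(\Psi_t,\eta)_2+(\Psi,\mu\cdot\partial_\theta U)_2+\big(i\Lambda_\bv\eta+(\tfrac14|\bv|^2+\la^{-2})\eta,\ i\Psi\big)_2 .
\end{align*}
We estimate these lines from the last to the first.

The fifth line is $O(h^{K'})$. By \eqref{tangent} and \eqref{Rest}, the fourth equals $-\la^{-4}\Mod\cdot((\eps,\cL Z)_2+O(h\nu))$. Each component of $(\eps,\cL Z)_2$ is $0$ or $2(\eps,Q)_2$. By Lemma \ref{lem:mod}, this line is $O(\sv^2\cN+h^{K'})$. By \eqref{vprop} and Hardy's inequality, the third line is $O(\ee\cN)$.

For the second line, let $\bv_U:=w_a+w_\la y$. Then
\[
\big(\partial_t+\Lambda_{\bv_U}-\tfrac i4|\bv_U|^2-i\la^{-2}\big)U=\la^{-2}\cT_\theta\Big(\mathcal DP+i\big(\tfrac{\la^3}2\Gamma_a\cdot y+\tfrac{\la^3}4\Gamma_\la|y|^2\big)P\Big)+\mu\cdot\partial_\theta U .
\]
By \eqref{Rest}, this term contributes $O(\sv^2\cN)$, and so does $(|\bv|^2-|\bv_U|^2)U$. It remains to consider $(R,\Lambda_{\bv-\bv_U}U)_2$. In (R1) and (R3), $\bv-\bv_U=B(\bm-y)$ on $\mathcal B$. Outside $\mathcal B$ we have $1\lesssim(\la\jy/\rr)^2$, so that region contributes $O(\sv\la\rr^{-2}\cN)=O(\ee\cN)$. In (R2), $\bv-\bv_U=(ka-w_a)+(k\la-w_\la)y$ for $|x|\le\sqrt t$, and $|w-kz|/\la\le\ee$. The region $|x|\ge\sqrt t$ is again negligible, since $|y|\gtrsim t^{1/2-p}$ there. So the second line equals $-B(R,\Lambda_{\bm-y}U)_2+O(\ee\cN)$.

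In the first line we have, up to errors $O(\ee)$,
\[
\nabla\bv=\nabla\bv_0+B\nabla\bm,\qquad\la^2\Delta\dv\bv=\la^2B\,\Delta\dv\bm,\qquad\dot\la/\la=k+B/\la,
\]
where the terms with $B$ are absent in (R2). In the term with $B\nabla\bm$ we may replace $\nabla_\bv$ by $\nabla$, at a cost $O(\sv^2\cN)$. Finally $\dv\bv_0=Nk$ for $|x|\le\sqrt t$, while in (R2) and (R3) we have $\int_{|x|\ge\sqrt t}|G|=o(\cN)$. This proves \eqref{dH}. The inequality follows from $\nabla\bv_0\ge k$.
\end{proof}

The term $-B\cQ$ has the right sign only if $B\ge0$, which we do not know yet. The next lemma controls the negative part of $B$. We write $s_\pm:=\max\{\pm s,0\}$.

\begin{lemma}[Local virial inequality]\label{lem:B}
Put $\tilde B:=B+\frac2{M_2}\cM$ in (R3), and $\tilde B:=B+\frac2{M_2}\cM+C_1t\la$ in (R1), with $C_1$ large. Then
\[
\frac d{dt}\tilde B_-^2\le(-2k+\ee)\tilde B_-^2-c\tilde B_-\cQ_++\ee\cN .
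\]
\end{lemma}

\begin{proof}
Use \eqref{mom} with $\bm$ in place of $\bv$. We have $|\bm_t|\lesssim\sv/\la$ and $|\bm\cdot\nabla V|\lesssim\rr^{-1-2\sigma}$. So the terms with $\bm_t$, $V$ and $g$ are $O(\la^{-3}h^2\nu+\cN/\rr+h^{K'})$. Also $\la^3(R,\Lambda_yU)_2=(R_0,\Lambda Q)_2+O(h\nu^2)$. Adding \eqref{wla}, we obtain
\[
\dot w_\la+\frac2{M_2}\dot\cM=\Gamma_\la+\frac4{M_2}\cQ+O\big(\la^{-3}h^2\nu+\cN/\rr+h^{K'}\big).
\]
The terms $k(\dot\la-w_\la)$ and $k\cM$ are bounded by the same error. For any $\delta>0$ we have $\la^{-3}h^2\nu\le\delta\la^{-3}\nu^2+C_\delta\la\sv^4$. By Lemma \ref{lem:coer}, in (R3)
\[
\dot{\tilde B}+k\tilde B\ge\Gamma_\la+\frac{p(1-p)\la}{t^2}-C\la\sv^4+c\cQ_+-\frac{C\cN}\rr\ge c\cQ_+-\frac{C\cN}\rr .
\]
The last step uses \eqref{tidal2} and $q(q-1)+p(1-p)>0$. In (R1), $\Gamma_\la=O(\la)$ and $\dot\la=\tilde B+O(\la)$. So for large $C_1$ and small $t$ we get $\dot{\tilde B}\ge C_1t\tilde B+c\cQ_+-C\cN$. In both cases we multiply by $-2\tilde B_-$ and use $|\tilde B|/\rr\le\ee$.
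\end{proof}

\begin{proposition}[Estimate of the remainder]\label{prop:disp}
We have $\cN\lesssim h^{K'}$, and $\theta$ is an approximate trajectory.
\end{proposition}

\begin{proof}
Put $\cG:=\cH+C_2\tilde B_-^2$ with $C_2$ large, where $\tilde B:=0$ in (R2). We have $|B-\tilde B||\cQ|\le\ee\cN$ and $\cQ_-\lesssim\cN/\rr+h^{K'}$. Hence $-B\cQ\le\tilde B_-\cQ_++\ee\cN+h^{K'}$. By Lemmas \ref{lem:coer}--\ref{lem:B},
\[
\dot\cG\le(-2k+\ee)\cG+h^{K'},\qquad\cN+\tilde B_-^2\lesssim\cG+h^{K'} .
\]
In (R2) and (R3) we have $2k-\ee\ge1/t$. So $\frac d{dt}(t\cG)\le h^{K'}$, while $t|\cG|\lesssim t^{2p-1}\to0$. In (R1), $\frac d{dt}(e^{-Ct}\cG)\le h^{K'}$. Here $\cG\to0$, because $\cN\to0$ and $B=\la/t+o(1)$. Integrating from $0$, we obtain in all cases
\[
\cN+\tilde B_-^2\lesssim h_*^{K'},\qquad h_*(t):=\sup_{(0,t]}\la\sv .
\]
It remains to show that $h_*\lesssim h$. This is clear in (R2). In the other regimes, Lemma \ref{lem:mod} shows that $\dot\la\ge k\la-h_*^{K'}$ in (R3), and $\dot\la\ge-C\la-h_*^{K'}$ in (R1). As $p>1-p$, in both cases $\frac d{dt}(\la\sv)\ge-Ch_*$. Hence $\la\sv\ge(1-Ct)h_*$.

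Now Lemma \ref{lem:mod} gives $|\mu|\lesssim h^{K'}$. In (R3), the bound on $\tilde B_-$ gives $tw_\la/\la\ge p-o(1)$.
\end{proof}

\section{Estimates for the linearised flow}\label{sec:lin}
In this section $\theta(t)$ is an exact trajectory from Lemma \ref{lem:ode}. We put $U:=U(\theta(t))$ and
\[
\cA d:=id_t+\Delta d+Vd+df(U)d .
\]
The real-linear equation $\cA d=0$ is well-posed in $L^2$ and in $\Sigma^1$ for $t>0$. Its flow preserves the form $(d_1,id_2)_2$. All exponents $C,C_0,C_1,\dots$ below depend only on $N$ and $\sigma$, and not on $K$.

\begin{lemma}\label{lem:lin}
If $\cA d=0$, then $\|d(t)\|_2\lesssim(t\tau)^{-C_0}\|d(\tau)\|_2$ for $t,\tau\in(0,t_0]$.
\end{lemma}

\begin{proof}
Let $d(\tau)\in\Sigma^1$. By \eqref{tangent} we can write $d=\bc\cdot\partial_\theta U+\eta$, where $\eta=\cT_\theta\eps$ and $(\eps,Z^*)_2=0$. Differentiating \eqref{Ueq} in $\theta$, we find
\[
\cA\eta=-\bc\cdot\partial_\theta\Psi-i\mu\cdot\partial_\theta U,\qquad\mu:=\dot\bc-d\cF(\theta)\bc .
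\]
This is \eqref{etaeq} with $G=\frac12\re(\bar\eta\,df(U)\eta)$, and with $\bc\cdot\partial_\theta\Psi$ in place of $\Psi$. The new $G$ is again gauge invariant and homogeneous. Since $|P|\approx Q$, the term $R=\partial_UG$ obeys \eqref{Rest}.

Put $\varkappa:=(d,U)_2$. Since $\cA(iU)=i\Psi$, we have $|\dot\varkappa|\lesssim t^{K'}(\cN^{1/2}+|\bc|)$. Also $(\partial_\theta U,U)_2=O(t^{K'})$. The proof of \eqref{modgen}, now without quadratic terms, gives
\[
|\Mod|+|(\eps,Q)_2|\lesssim h^2\nu+|\varkappa|+t^{K'}|\bc| .
\]
Define $\cH$ with the new $G$ and $\Psi$. The proofs of Lemmas \ref{lem:coer} and \ref{lem:dH} apply, with these bounds replacing Lemma \ref{lem:mod}. We now have $|B|\le(q+2)\la/t$. So they give
\[
c\cN-t^{-C}\varkappa^2-t^{K'}|\bc|^2\le\cH\le C\cN+t^{K'}|\bc|^2,\qquad|\dot\cH|\le\frac Ct\cN+t^{-C}\varkappa^2+t^{K'}|\bc|^2 .
\]
For small $t$, the constants $c$ and $C$ do not depend on $K$ or on the data. Indeed, they come from \eqref{coer} and from the four explicit terms of \eqref{dH}, in which $P\to Q$.

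Similarly $|\partial_z\Gamma|\le Ct^{-2}$ and $|\partial_w\Gamma|\le t^{-1}$, and $\cF$ does not depend on $\gamma$. So for large $C_1$, the quantity $|\bc|_t^2:=|\bc_z|^2+t^2|\bc_w|^2+t^{C_1}\bc_\gamma^2$ satisfies
\[
\Big|\frac d{dt}|\bc|_t^2\Big|\le\frac Ct|\bc|_t^2+t^{-C}(\cN+\varkappa^2).
\]
For large $C_2$, the function $\Phi:=t^{-C_2}\varkappa^2+\cH+t^{C_2}|\bc|_t^2$ therefore satisfies $|\dot\Phi|\le C_3\Phi/t$. It is comparable to $\|e^{-i\Theta}d\|_{H^1}^2$ up to fixed powers of $t$, where $\bv_0=2\nabla\Theta$.

Hence the map $\mathcal S:e^{-i\Theta(\tau)}d(\tau)\mapsto e^{-i\Theta(t)}d(t)$ and its inverse have norm $O((t\tau)^{-C_0})$ on $H^1$. Since $\mathcal S$ is symplectic, its adjoint is $-i\mathcal S^{-1}i$. So $\mathcal S$ obeys the same bound on $H^{-1}$. Interpolation gives the bound on $L^2$.
\end{proof}

\begin{lemma}\label{lem:pert}
There is $C_4$ with the following property. Let $0<t_1<t_2\le t_0$ and $m\geq C_4$. Let $d\in C([t_1,t_2],H^1)$ satisfy
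\[
|\cA d|\le\cW|d|+|g|,\qquad\|\cW(t)\|_{r_0}\le t^{C_4},\qquad\|g(t)\|_{r_1'}\le t^m .
\]
Then $\|d(t)\|_2\lesssim t_1^{-C_4}\|d(t_1)\|_2+t^{m-C_4}$. If $g=0$, the last term can be omitted.
\end{lemma}

\begin{proof}
Put $X(t):=\|d\|_{S([t_1,t])}$. Let $d_1$ solve $(i\partial_t+\Delta+V)d_1=\cA d$ with $d_1(t_1)=d(t_1)$. By the Strichartz estimates,
\[
\|d_1\|_{S([t_1,t])}\lesssim\|d(t_1)\|_2+t^{C_4}X(t)+t^m .
\]
The function $d_2:=d-d_1$ solves $\cA d_2=-df(U)d_1$, and $\|df(U)\|_\infty\lesssim t^{-C}$. Lemma \ref{lem:lin} gives $\|d_2(t)\|_2\lesssim\int_{t_1}^t\tau^{-C}\|d_1(\tau)\|_2d\tau$. A second use of the Strichartz estimates gives the same bound for $\|d_2\|_{S([t_1,t])}$, with a larger $C$. Hence
\[
X(t)\lesssim t_1^{-C}\|d(t_1)\|_2+t^{C_4-C}X(t)+t^{m-C}.
\]
It suffices to take $C_4=C+1$ and $t_0$ small.
\end{proof}

We apply this lemma through the inequality
\begin{equation}\label{diff}
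|f(U+\eta_1)-f(U+\eta_2)-df(U)(\eta_1-\eta_2)|\le\cW|\eta_1-\eta_2|,\qquad\|\cW\|_{r_0}\lesssim t^{-C}\big(\|\eta_1\|_{s_0}+\|\eta_2\|_{s_0}\big)^{\min\{1,\frac4N\}},
\end{equation}
valid for $\|\eta_j\|_{s_0}\le1$. It follows from the H\"older continuity of $df$.

\section{Proof of Theorems \ref{thm:plus} and \ref{thm:minus}}\label{sec:proof}
\begin{proof}[Existence]
Given the parameters, let $\bar\theta$ be the trajectory from Lemma \ref{lem:ode}, and put $U:=U(\bar\theta(t))$. For one of the exponents $K'$, which we call $K_0$, the quantities $\|\Psi\|_{r_1'}$, $\|\Psi\|_{H^{-1}}$ and $|E_U-E_0|$ are at most $t^{K_0}$.

As in \cite{Me1}, take $t_n\searrow0$ and let $u_n=U+\eta_n$ be the solution with $\eta_n(t_n)=0$. Assume that $\|\eta_n(t)\|_{H^1}\le t^{K_0/4}$ on an interval $[t_n,t_2]$. By \eqref{diff} and Lemma \ref{lem:pert}, $\|\eta_n\|_2\lesssim t^{K_0-C}$ there. Expand $E(U+\eta_n)=E_U(t_n)$, using $E'(U)=iU_t-\Psi$ and $\|U_t\|_2\lesssim t^{-C}$. This gives
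\[
\|\nabla\eta_n\|_2^2\lesssim t^{-C}\|\eta_n\|_2+t^{K_0}\lesssim t^{K_0-C},
\]
which improves the assumption. So $u_n$ exists on $[t_n,t_0]$ and satisfies the bound there, with $t_0$ independent of $n$.

For $n'>n$, Lemma \ref{lem:pert} applied to $u_{n'}-u_n$ on $[t_n,t_0]$ shows that $\|u_{n'}-u_n\|_2\lesssim t_n^{K_0-C}$. So $u_n$ converges in $L^2$, locally uniformly in $t$. The limit $\bar u$ is an $H^1$ solution with $\|\bar u-U\|_{H^1}\le t^{K_0/4}$. Hence $\|\bar u\|_2^2=M$ and $E(\bar u)=\lim_{t\to0}E_U=E_0$. By Lemma \ref{lem:asy}, $\bar u$ has the required core. In (R2), $U$ is radial, and hence so is $\bar u$.
\end{proof}

\begin{proof}[Classification and uniqueness]
Let $u$ be any minimal-mass blow-up solution. It lies in $\Sigma^1$ by Lemma \ref{lem:point}. By Propositions \ref{prop:dec} and \ref{prop:disp}, $u=U(\theta)+\eta$, where $\theta$ is an approximate trajectory and $\|\eta\|_2+\|\eta\|_{s_0}\lesssim t^{K'}$. If $V<0$, the regime is (R1) by Lemma \ref{lem:point}.

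Let $\bar\theta$ and $\bar u$ be the exact trajectory and the solution constructed above for the data of $\theta$. After multiplying $u$ by a constant phase, Lemma \ref{lem:ode} gives $\theta-\bar\theta=O(t^{K'})$. So both $u$ and $\bar u$ are within $O(t^{K'})$ of $U(\bar\theta)$ in $L^2\cap L^{s_0}$. By \eqref{diff} and Lemma \ref{lem:pert},
\[
\|u(t)-\bar u(t)\|_2\lesssim t_1^{-C_4}\|u(t_1)-\bar u(t_1)\|_2\lesssim t_1^{K'-C_4}\qquad(0<t_1<t\le t_0).
\]
Letting $t_1\to0$, we obtain $u=\bar u$. In particular $E(u)=E_0$. The type and the remaining data are read off from the core of $u$. So the parameters in the theorems determine $u$ up to a constant phase.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:W}}\label{app:W}
The notation of this appendix is local.

\emph{Step 1: a property of $Q$.} Regard $b:=-Q'/(rQ)$ as a function of $\xi=r^2$. It is smooth and positive on $[0,\infty)$, and $rb\to1$ at infinity. We claim that $n:=(1/b)'$ satisfies
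\begin{equation}\label{nbound}
0<n\le1/N .
\end{equation}
With $T:=Q^{4/N}$, the equation for $Q$ gives $2\xi b'=\xi b^2-Nb+T-1$ and $T'=-\frac2NbT$. Differentiate the first equation, and put $\alpha:=2\xi b(1+2n)-(N+2)$. We get
\[
2\xi n'=\alpha n+\frac{2T}{Nb}-1=\alpha\Big(n-\frac1N\Big)+\frac2N\Big(\frac1b-1\Big),
\]
where the second form uses $T=1+Nb-\xi b^2(1+2n)$.

Suppose that $n>1/N$ on a maximal interval with endpoints $\xi_1<\xi_2$. The second form gives $1/b\ge1$ at $\xi_1$, also when $\xi_1=0$. Since $1/b$ increases on the interval, a finite $\xi_2$ would satisfy $n'(\xi_2)>0$, which is impossible. So $1/b\ge\xi/N-C$ for large $\xi$. This contradicts $rb\to1$. Hence $n\le1/N$.

It follows that $(T/b)'=T(n-2/N)<0$. The second form gives $n(0)>0$. If $n$ had a first zero, then $2T/(Nb)-1$ would be nonpositive there and negative afterwards. By the first form, $n$ would stay negative. This contradicts $b\to0$, and \eqref{nbound} is proved.

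\emph{Step 2: reduction to a Riesz potential.} By homogeneity we may take $\la=1$. Put $m:=M_2/M$ and $\varphi:=V*Q^2=W(\cdot,1)$. Then
\[
\kappa_a-\kappa_\la=\frac2{M_2}\cU,\qquad\cU:=-(m+r^2)\frac{\varphi'}r-2\sigma\varphi .
\]
The conformal field $X:=(m-|x|^2)e_1+2x_1x$ satisfies $\dv X=2Nx_1$ and $(X(x)-X(y))\cdot(x-y)=(x_1+y_1)|x-y|^2$. Hence
\[
(X\cdot\nabla+2\sigma x_1)(V*Q^2)=V*\big((X\cdot\nabla+2(N-\sigma)x_1)Q^2\big).
\]
That is,
\[
x_1\cU=V*(x_1g),\qquad g:=2bQ^2\Big(m+\xi-\frac{N-\sigma}b\Big).
\]
Put $d:=N+2$ and $\beta:=2\sigma+2<d$. By Bochner's relation for the Fourier transform of $x_1$ times a radial function \cite[Chapter IV]{SW}, we have $\cU=c\,|x|^{-\beta}*g$ as radial functions on $\R^d$, with $c>0$.

By \eqref{nbound}, $b$ is decreasing, and the last factor of $g$ is strictly increasing. If $g\ge0$, then $\cU>0$. Otherwise $g<0$ on $[0,r_*)$ and $g>0$ on $(r_*,\infty)$ for some $r_*>0$, and $g_-$ is nonincreasing.

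Integration by parts in $\R^N$ gives $\int2b|y|^{2-2s}Q^2=(N-2s)\int|y|^{-2s}Q^2$ for $s=0$ and $s=\sigma$. Therefore $\cU(0)$ is a positive multiple of
\[
\int_{\R^N}|y|^{-2\sigma}g=\frac2M\Big(\int|y|^2Q^2\int b|y|^{-2\sigma}Q^2-\int b|y|^2Q^2\int|y|^{-2\sigma}Q^2\Big).
\]
This is positive by Chebyshev's inequality for the measure $|y|^2Q^2dy$, since $b$ and $|y|^{-2\sigma-2}$ both decrease.

\emph{Step 3: positivity.} Let $\Phi(r)$ be the mean of $|x-y|^{-\beta}$ over $y\in S^{d-1}$, for $|x|=r$. Then
\[
\cU(r)=c\int_{\R^d}\Phi(r/|y|)\,|y|^{-\beta}g(y)\,dy .
\]
If $\beta\le d-2$, the kernel is superharmonic, so $\Phi$ is nonincreasing. The sign pattern of $g$ then gives $\cU(r)\ge\Phi(r/r_*)\cU(0)>0$.

If $\beta>d-2$, then $|x|^{-\beta}*g_+$ is radial and subharmonic in $\{|x|<r_*\}$, hence nondecreasing there. The function $|x|^{-\beta}*g_-$ is nonincreasing. So $\cU\ge\cU(0)>0$ on $[0,r_*]$. For $r>r_*$ we have $(-\Delta)^{(d-\beta)/2}\cU>0$, where $0<(d-\beta)/2<1$. So $\cU$ has no global minimum in that region. Since $\cU\to0$ at infinity, $\cU>0$ everywhere.

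Finally, $dW=\frac12(\kappa_a-\kappa_\la)M_2\la\,d\la$ on $\{|z|=1\}$. \qed

\section{Proof of Lemma \ref{lem:half}}\label{app:half}
We separate the waves that move to the left from those that move to the right. Related splittings are used in \cite{KPV,IK,KLVZ}. The function $\tilde v:=\chi_{d,l}v$ solves
\[
i\tilde v_t+\Delta\tilde v=g_1+g_2,\qquad|g_1|\le\cW|v|1_{x_1>d},\qquad g_2:=2\partial_1(\chi_{d,l}'v)-\chi_{d,l}''v .
\]
Write $(1-P_l)\tilde v$ by Duhamel's formula from $t_1$, and $P_l\tilde v$ by Duhamel's formula from $t_2$. The multiplier $P_l$ is bounded on $L^2$ and $L^{r_1}$, uniformly in $l$. By the Strichartz estimates, the free evolutions give the two data terms of \eqref{half1}. The contribution of $g_1$ is at most $2^{-8}X(d)$ if $t_2-t_1$ is small. We also assume $t_2-t_1\le1/8$.

The source $g_2$ is supported in $\{x_1\le d+l\}$, and we estimate its contribution on $\{x_1>d+2l\}$. In the variable $x_1$ the relevant kernels are
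\[
\int e^{i(\delta\xi-\tau\xi^2)}m(\xi/l)\,\xi^jd\xi,\qquad j=0,1,\quad\delta\ge l .
\]
Here either $m$ is supported in $(-\infty,2]$ and $0\le\tau\le1/8$, or $m$ is supported in $[1,\infty)$ and $\tau\le0$. In both cases the derivative of the phase is at least $c(\delta+|\tau\xi|)$. Three integrations by parts bound the kernels by $Cl^{j+1}(l\delta)^{-3}$, uniformly in $\tau$.

In the remaining $N-1$ variables, the free group maps $L^2$ to $L^\infty L^2\cap L^{q_1}L^{r_1}$ on bounded time intervals. This follows from the Strichartz estimates in $\R^{N-1}$. By Minkowski's inequality, the contribution of $g_2$ is at most $C(l^{-4}+l^{-7})Y$. This proves \eqref{half1}.

Let $\mathcal R$ be the bracket in \eqref{half2}, and put $d_n:=d_0+2^{-n}l$. By \eqref{half1}, $X(d_n)\le2^{-8}X(d_{n+1})+C_l2^{7n}\mathcal R$. Since $X(d_n)\le X(d_0)<\infty$, iteration gives \eqref{half2}. \qed

\end{document}
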